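\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\def\dfn#1{{\em #1}}

\begin{document}

\title{Contact structures in higher dimensions are deformations of foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every contact structure on a closed manifold of dimension at least five is a deformation of a smooth foliation, extending a 3--dimensional theorem of Mori and Etnyre. In fact it is a deformation of every hyperplane field homotopic to it. The deformation is smooth for positive time and converges in a H\"older topology as time goes to zero.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
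\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Eliashberg and Thurston \cite{ET} showed that, with one exception, oriented $C^2$-foliations of closed oriented 3--manifolds are $C^0$-limits of contact structures, and they asked whether every contact structure arises by deforming a foliation. Mori \cite{Mori02} and Etnyre \cite{Etnyre} used open books to prove that this is so for cooriented contact structures in dimension three. The question makes sense in every odd dimension. We call a contact structure $\xi$ a \dfn{$C^\theta$-deformation} of a hyperplane field $\zeta$ if there is a smooth family of contact structures $\xi_t$, $t\in(0,1]$, such that $\xi_1=\xi$ and $\xi_t\to\zeta$ in the $C^\theta$-topology as $t\to0$. By Gray's theorem the $\xi_t$ are all isotopic to $\xi$.

Above dimension three the known results concern special contact structures. Mori \cite{Mori09} obtained a $C^\infty$-deformation from a foliation when $\xi$ has a supporting open book whose binding carries a nowhere zero closed 1-form annihilating the Reeb field. This applies to the standard $S^5$, but never to a simply connected binding. Bertelson and Meigniez \cite{BM} deformed certain foliations of manifolds with boundary into contact structures, and Gironella and Toussaint \cite{GT} gave examples on closed manifolds. Further examples, and obstructions to approximations that respect additional symplectic data, are in \cite{CG,GY}. Here we treat all contact structures.

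\begin{thm}\label{main}
For each $n\geq2$ there is a $\theta>0$ such that every contact structure $\xi$ on a closed $(2n+1)$--manifold $M$ is a $C^\theta$-deformation of a $C^\infty$-foliation. If $M$ is connected and $\xi$ is cooriented, the foliation can be chosen with all leaves dense.
\end{thm}

Thus cooriented contact structures on closed manifolds are deformations of foliations in all odd dimensions from three on. In one respect Theorem~\ref{main} falls short of the 3--dimensional result: there the convergence as $t\to 0$ is $C^\infty$, and we only obtain a small H\"older exponent. In another respect it can be made much stronger, because one may prescribe the limit.

\begin{thm}\label{flex}
For each $n\geq2$ there is a $\theta>0$ such that every contact structure on a closed $(2n+1)$--manifold is a $C^\theta$-deformation of every smooth hyperplane field homotopic to it.
\end{thm}

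The homotopy here is only through hyperplane fields, and the hypothesis is clearly necessary. Theorem~\ref{flex} is false for $n=1$, even with $\theta=0$, by the stability theorem of Colin \cite{Colin}. For every $n$ it is false with $\theta>n/(n+1)$, as we will see.

The proof does not use open books. It rests on a local perturbation of a contact form whose curvature is concentrated along closed coisotropic submanifolds, so that it does not affect the leading term of the contact condition. This is akin to Gompf's perturbation of a symplectic form along a Lagrangian surface \cite{Gompf}. We add many small copies of this perturbation and iterate in the manner of Nash \cite{Nash}, smoothing between stages as in \cite{CDS}. The last section discusses consequences, among them a higher dimensional form of the Eliashberg--Thurston approximation theorem.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
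\section{Foliations and local models}\label{models}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

From now on $n\geq 2$. All we need from foliation theory is the following existence theorem.

\begin{thm}[Thurston, 1976 \cite{Thurston}; Meigniez, 2017 \cite{Meigniez}]\label{existence}
Every hyperplane field on a closed manifold is homotopic to the tangent field of a $C^\infty$-foliation. If the manifold is connected and of dimension at least four, and the field is cooriented, then the foliation can be chosen with all leaves dense.
\end{thm}

Theorem~\ref{main} follows at once from Theorems~\ref{flex} and~\ref{existence}.

We describe hyperplane fields by nowhere zero 1-forms. If the fields are not coorientable, the forms take values in a flat line bundle with structure group $\{\pm1\}$, which a homotopy of hyperplane fields does not change. Our constructions take place in coordinate balls, so this case needs no separate treatment. We write $\|\cdot\|$ for the $C^0$-norm.

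To obtain a H\"older exponent we keep track of polynomial bounds in a large parameter $N$. A number is \dfn{moderate} if its absolute value is at most $KN^C$. A map or a form is moderate if, for every $r$, its $C^r$-norm is at most $K_rN^{C_r}$. For a contact form $\alpha$ to be called moderate we also require $1/|\alpha\wedge(d\alpha)^n|$ to be moderate. When we say that moderate data produce moderate objects, we mean that the new exponents depend only on $n$ and the old exponents. The new factors $K_r$ may also depend on the old factors and on fixed choices such as charts, but not on $N$. Sums, products and compositions of moderate objects are moderate. By Gronwall's inequality so is the flow, for times in $[-1,1]$, of a moderate vector field of $C^1$-norm at most $C\log N+K$.

Let $\lambda$ be the radial Liouville form on $\R^{2n}=\C^n$, oriented by $(d\lambda)^n$, and let $D(r)\subset\R^{2n}$ be the open ball of radius $r$. Choose a diffeomorphism $\sigma$ from $\R^{2n-1}$ to the complement of a point in $S^{2n-1}$ so that the embedding
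\[
j\colon\R\times\R^{2n-1}\to\C^n,\qquad j(X,Y)=e^X\sigma(Y),
\]
preserves orientation. Then $\beta=\sigma^*\lambda$ is a contact form and $j^*\lambda=e^{2X}\beta$. Since $n\geq2$, there is a nonzero function $S^{2n-1}\to[0,\infty)$ that is constant on Hopf circles and vanishes near the Hopf circle through the omitted point. \emph{This is the only place where the dimension matters.} Its pull-back $\chi$ to $\R^{2n-1}$ has compact support and is invariant under the Reeb field of $\beta$, so
\begin{equation}\label{integral}
d\chi\wedge(d\beta)^{n-1}=0.
\end{equation}
After composing $\sigma$ with a dilation we may assume that $\chi$ is supported in $\{|Y|<\frac1{40}\}$, and we normalize it to have integral 1. We also fix a function $b\geq0$ on $\R$ with integral 1 and support in $(-\frac1{40},\frac1{40})$.

\begin{lem}\label{model}
On $\R\times\R^{2n-1}\times\R$, with coordinates $(X,Y,Z)$, let $\mu=dZ+c\,e^{2X}\beta$ with $c>0$, and let $f=f_0(X,Z)\chi(Y)$. Then $\mu'=\mu+f\,dX$ satisfies
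\[
\mu'\wedge(d\mu')^n=\bigl(1+\tfrac12\partial_Zf\bigr)\,\mu\wedge(d\mu)^n.
\]
\end{lem}

\begin{proof}
Put $u=c\,e^{2X}$. Then $d\mu'=dX\wedge(2u\beta-df)+u\,d\beta$. Using $(d\beta)^n=0$ and \eqref{integral} we get
\[
(d\mu')^n=nu^{n-1}\,dX\wedge(2u\beta-\partial_Zf\,dZ)\wedge(d\beta)^{n-1}.
\]
Hence $\mu'\wedge(d\mu')^n=nu^n(2+\partial_Zf)\,dZ\wedge dX\wedge\beta\wedge(d\beta)^{n-1}$.
\end{proof}

The point is that $c$ may be arbitrarily small compared with $f$. The next two lemmas let us place this model inside any contact manifold.

\begin{lem}\label{isotopy}
Let $S$ be a linear automorphism of $\R^{2n}$ with $\det S>0$ and with $S,S^{-1}$ moderate. There are a number $c>0$ and an isotopy $h_t$, $t\in[0,1]$, starting at the identity and supported in $D(\frac1{10})$, such that $S\circ h_1=c\,j$ on $D(\frac1{20})$. The numbers $c^{\pm1}$ and the maps $(t,w)\mapsto h_t^{\pm1}(w)$ are moderate.
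\end{lem}

\begin{proof}
Fix $c_0>0$ so small that $c_0j$ maps the closure of $D(\frac1{20})$ into $D(\frac1{20})$. By the disk theorem there is an isotopy $h^0_t$ supported in $D(\frac1{10})$ with $h^0_1=c_0j$ on $D(\frac1{20})$. It does not depend on $S$. By polar decomposition, $S^{-1}=\|S^{-1}\|\,e^{A_2}e^{A_1}$. Here $A_1$ is symmetric and nonpositive with $\|A_1\|\leq\log(\|S\|\|S^{-1}\|)$, and $A_2$ is skew with $\|A_2\|\leq\pi$. Fix a cutoff function $\psi$ supported in $D(\frac1{10})$ and equal to 1 on $D(\frac1{20})$, and let $h^i_t$ be the flow of $w\mapsto \psi(w)A_iw$. These flows are moderate. For $t\geq0$ they map $D(\frac1{20})$ into itself and equal $e^{tA_i}$ there. Take $h_t=h^2_th^1_th^0_t$ and $c=c_0/\|S^{-1}\|$.
\end{proof}

In the next lemma $(x,y,z)$ are coordinates on $\R\times\R^{2n-1}\times\R$, and $\bar z$ is the last coordinate of $\R^{2n}\times\R$.

\begin{lem}\label{darboux}
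Let $\alpha$ be a moderate positive contact form on an open set $U\subset\R^{2n+1}$ with $\alpha(\partial_z)=1$, and let $q$ lie in a fixed compact subset of $U$. On a ball about $q$, whose radius has moderate inverse, there are a moderate embedding $\Phi$ into $\R^{2n}\times\R$ and a moderate function $\kappa$ with
\[
\Phi^*(d\bar z+\lambda)=\kappa\alpha,\qquad \Phi(q)=0,\qquad\kappa(q)=1.
\]
Moreover $D\Phi_q(x,y,z)=\bigl(T(x,y),\alpha_q(x,y,z)\bigr)$, where $\det T>0$ and $T,T^{-1}$ are moderate.
\end{lem}

\begin{proof}
Take $q=0$. Let $\kappa_0$ be the affine function with $\kappa_0(0)=1$ and $d\kappa_0=(\iota_{\partial_z}d\alpha)_0$. Then $\partial_z$ spans the kernel of $d(\kappa_0\alpha)_0$, so this 2-form is a positive symplectic form in the variables $(x,y)$. It is moderate and its Pfaffian has moderate inverse. By the orthogonal normal form of a skew matrix, it equals $T^*d\lambda$ with $T$ as in the statement.

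The first order Taylor polynomial of $\kappa_0\alpha-T^*\lambda$ is closed. So it equals $d\bar z$ for a quadratic polynomial $\bar z$ with $\bar z(0)=0$ and $d\bar z_0=\alpha_0$. In the coordinates $(T(x,y),\bar z)$ the forms $\kappa_0\alpha$ and $d\bar z+\lambda$ have the same 1-jet at the origin. On a ball whose radius has moderate inverse, the segment between them therefore consists of moderate contact forms. The vector field that Gray's argument associates with this segment is moderate and has zero 1-jet at the origin. On a smaller ball of the same kind its $C^1$-norm is at most 1. Its flow therefore exists up to time one on a third such ball, is moderate, and fixes the origin with derivative the identity. Composing this flow with the coordinates $(T(x,y),\bar z)$ gives $\Phi$, and $\kappa=(\Phi^*(d\bar z+\lambda))(\partial_z)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
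\section{Proof of Theorem~\ref{flex}}\label{construction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We first show that, up to a small error, a form $a\,dx$ can be added to a contact form without changing its isotopy class. No assumption is made that $\alpha+a\,dx$ is contact. We then write a general 1-form as a sum of such forms, and finally we iterate.

\begin{prop}\label{primitive}
Fix a connected open set $U\subset\R\times\R^{2n-1}\times\R$ and a compact subset of $U$. Let $a$ be a moderate function supported in that subset with $|a|\leq1$. Let
\[
\alpha=dz+p_0\,dx+p\cdot dy,\qquad p_0^2+|p|^2\leq1,
\]
be a moderate contact form on $U$. For $N$ large there is a piecewise smooth path of moderate contact forms $\alpha_t$, $t\in[0,2]$, equal to $\alpha$ outside a compact subset of $U$, such that $\alpha_0=\alpha$ and
\[
\|\alpha_s-\alpha\|\leq N^{-2},\qquad \|\alpha_{1+s}-\alpha-s\,a\,dx\|\leq N^{-2}\qquad\text{for all } s\in[0,1].
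\]
The bounds expressing moderateness are uniform in $t$.
\end{prop}

\begin{proof}
Reflecting one of the $y$-coordinates if necessary, we assume that $\alpha$ is positive. Set
\[
m=\lceil N^3\rceil,\qquad L=m^{2n+1}.
\]
We use one more parameter $\delta>0$, which is chosen last. The letter $B$ denotes a moderate number that is independent of $\delta$ and may increase from line to line. The constants in $O(\cdot)$ depend only on $n$. Throughout we assume that $B\delta$ is small.

\medskip
\noindent\emph{Step 1: a pattern with average $a\,dx$.}
For $|p|\leq 1$ put
\[
G_p(Y,W)=\chi(Y)\,b(W+p\cdot Y).
\]
This function has integral 1 and is supported in the interior of $[-\frac12,\frac12]^{2n}$. Let $\widehat G_p$ be its $\Z^{2n}$-periodic extension. Let $w_k$, $k\in\Z$, be a sequence of period $m^{2n}$ that runs through the points of $\frac1m\Z^{2n}\cap[0,1)^{2n}$. For $\tau\in\R$ and $u\in\R^{2n}$ define
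\[
H(p,\tau,u)=\sum_{k\in\Z}b(\tau-k)\,\widehat G_p(u-w_k).
\]
The function $H$ has period $m^{2n}$ in $\tau$. Its mean over $\tau$ is a Riemann sum for $\int G_p$:
\[
\overline H(p,u)=m^{-2n}\sum_{k=1}^{m^{2n}}\widehat G_p(u-w_k)=1+O(1/m).
\]
The function $P(p,\tau,u)=\int_0^\tau(H-\overline H)\,d\tau$ is also periodic in $\tau$, so $P$ and its first derivatives are $O(m^{2n})$. Write $v=(y,z)$, and let $p$ now be the coefficient of $\alpha$, a function on $U$. Define
\[
A=a\,H\Bigl(p,\frac x\delta,\frac v{L\delta}\Bigr),\qquad
g=\delta\,a\,P\Bigl(p,\frac x\delta,\frac v{L\delta}\Bigr).
\]
Differentiation gives $dg=a(H-\overline H)\,dx+O(m^{2n}/L)+O(B\delta)$. Since $m^{2n}/L=1/m$, we have
\begin{equation}\label{average}
A\,dx-dg=a\,dx+O(1/m+B\delta).
\end{equation}
We also record that
\begin{equation}\label{sizes}
g=O(m^{2n}\delta),\quad dg=O(1),\quad \partial_zg=O(1/m+B\delta),\quad \partial_zA=O\Bigl(\frac1{L\delta}+B\Bigr).
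\end{equation}

\medskip
\noindent\emph{Step 2: adding $A\,dx$.}
Let $Q=[-\frac12,\frac12]^{2n+1}$, with coordinates $(X,Y,W)$. For each point $q=(k\delta,L\delta(w_k+l))$, with $k\in\Z$ and $l\in\Z^{2n}$, put
\[
\Lambda_q(X,Y,W)=q+(\delta X,L\delta Y,L\delta W).
\]
The cells $\Lambda_q(Q)$ tile $\R^{2n+1}$. On such a cell, freezing $a$ and $p$ at $q$ gives
\begin{equation}\label{frozen}
A\circ\Lambda_q=a(q)F+O(B\delta),\qquad F=b(X)\,G_{p(q)}(Y,W).
\end{equation}
We leave $\alpha$ unchanged on the cells with $a(q)=0$. The others lie in $U$, and we treat them one at a time. Fix one and write $\Lambda=\Lambda_q$.

Take $\Phi,\kappa,T$ from Lemma~\ref{darboux} at the point $q$, and set
\[
S(X,Y)=T(X/L,Y),\qquad Z=W+p(q)\cdot Y+p_0(q)X/L.
\]
The linear part of $(L\delta)^{-1}\Phi\circ\Lambda$ is $\Theta=(S(X,Y),Z)$, and $\Theta^{\pm1}$ are moderate. Thus $\Phi\circ\Lambda=L\delta\,\Theta\circ E$, where $E$ is a moderate map with
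\[
\|E-\mathrm{id}\|_{C^1(Q)}\leq B\delta.
\]
Also $\kappa\circ\Lambda=1+O(B\delta)$. Since $\lambda$ is homogeneous of degree two,
\begin{equation}\label{rescaled}
\Lambda^*\alpha=\frac{L\delta}{\kappa\circ\Lambda}\,E^*\mu_0,\qquad\text{where }\ \mu_0=dZ+L\delta\,S^*\lambda.
\end{equation}

We now deform $\mu_0$, using $(X,Y,Z)$ as coordinates. Take $h_t$ and $c$ from Lemma~\ref{isotopy}. Fix a cutoff function $\rho\colon\R\to[0,1]$ equal to 1 for $|Z|\leq\frac15$ and to 0 for $|Z|\geq\frac3{10}$. Put
\[
\phi_t(X,Y,Z)=(h_{t\rho(Z)}(X,Y),Z).
\]
For $s\in[0,1]$ define
\[
\mu_s=\phi_s^*\mu_0,\qquad \mu_{1+s}=\mu_1+s\,\frac{a(q)}L\,F\,dX.
\]
The forms $\mu_s$ are contact. Since $\phi_s$ preserves $Z$ and is moderate independently of $\delta$,
\begin{equation}\label{close}
\mu_s=dZ+O(B\delta)\quad\text{on }[-1,1]^{2n+1}.
\end{equation}
In the present coordinates $F=b(X)\,b(Z-p_0(q)X/L)\,\chi(Y)$. Its support lies in $D(\frac1{20})\times(-\frac15,\frac15)$, and on this set
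\[
\mu_1=dZ+L\delta c^2e^{2X}\beta.
\]
So Lemma~\ref{model} applies with $f=s\,a(q)F/L$. As $\partial_Zf=O(1/L)$, the form $\mu_{1+s}$ is contact, and its volume form is at least half that of $\mu_1$.

On $D(\frac1{10})\times\R$ we have $|Z-W|\leq\frac1{10}$. Hence all the $\mu_t$ agree with $\mu_0$ outside the cube $[-\frac25,\frac25]^{2n+1}$ of the coordinates $(X,Y,W)$, and so $E^*\mu_t=E^*\mu_0$ near $\partial Q$. Define $\alpha_t'$ on the cell by replacing $\mu_0$ with $\mu_t$ in \eqref{rescaled}. These forms equal $\alpha$ near the boundary of the cell. Doing this on all the cells gives a path of contact forms $\alpha_t'$, $t\in[0,2]$, on $U$.

Under $\Lambda$ the forms $L\delta\,dX$, $L\delta\,dY$, $L\delta\,dW$ correspond to $L\,dx$, $dy$, $dz$. Therefore \eqref{frozen} and \eqref{close} give, for $s\in[0,1]$,
\begin{equation}\label{added}
\alpha'_s=\alpha+O(B\delta),\qquad\alpha'_{1+s}=\alpha+sA\,dx+O(B\delta).
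\end{equation}

\medskip
\noindent\emph{Step 3: removing the oscillation.}
Let $\Psi_s(x,y,z)=(x,y,z-s\,g(x,y,z))$. By \eqref{sizes} this is a compactly supported isotopy of $U$, with derivative $O(1)$ and Jacobian at least $\frac12$. Since $\alpha(\partial_z)=1$,
\[
\Psi_s^*\alpha=\alpha-s\,dg+O(B\delta).
\]
Moreover $\Psi_s^*dx=dx$, and
\[
|A\circ\Psi_s-A|\leq\|\partial_zA\|\,\|g\|=O(1/m+B\delta).
\]
Put $\alpha_s=\alpha'_s$ and $\alpha_{1+s}=\Psi_s^*\alpha'_{1+s}$ for $s\in[0,1]$. These are contact forms, and by \eqref{added} and \eqref{average}
\[
\alpha_{1+s}=\alpha+s(A\,dx-dg)+O(1/m+B\delta)=\alpha+s\,a\,dx+O(1/m+B\delta).
\]
Finally choose $\delta=N^{-3}/B$. The errors are then $O(N^{-3})$, and so at most $N^{-2}$ for $N$ large.

With this choice $\delta^{-1}$ is moderate. The form $\mu_0$ is then a moderate contact form on $[-1,1]^{2n+1}$, because its volume form is $n!\,(L\delta)^n\det S$ times the Euclidean one. The maps $\phi_s$, $E$, $\Lambda$, $\Psi_s$ and the conformal factor in \eqref{rescaled} are moderate and have moderate inverses. Passing from $\mu_1$ to $\mu_{1+s}$ adds a moderate form and at worst halves the volume. So the $\alpha_t$ are moderate contact forms, uniformly in $t$.
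\end{proof}

Now fix a closed $(2n+1)$--manifold $M$ with a Riemannian metric. Call a contact form $\alpha$ on $M$ \dfn{$N$-controlled} if $\|\alpha\|_{C^2}\leq N$ and $|\alpha\wedge(d\alpha)^n|\geq1/N$ everywhere.

\begin{prop}\label{stage}
There is a $C\geq2$, depending only on $n$, such that for every nowhere zero 1-form $\eta$ on $M$ there are $\epsilon,K,N_*>0$ with the following property. Let $N\geq N_*$, let $\alpha$ be an $N$-controlled contact form, and let $\eta'$ be a 1-form with $\|\eta'\|_{C^2}\leq N$. Suppose that $\|\alpha-\eta\|\leq\epsilon$ and $\|\eta'-\eta\|\leq\epsilon$. Then there is a smooth path of $N^C$-controlled contact forms $\alpha_t$, $t\in[0,1]$, with $\alpha_0=\alpha$ and
\[
\|\alpha_t-\eta'\|\leq K\|\alpha-\eta'\|+1/N,\qquad\|\alpha_1-\eta'\|\leq1/N.
\]
\end{prop}

\begin{proof}
Near each point of $M$ there are coordinates $x_0,\dots,x_{2n}$ in which all the coefficients $\eta(\partial_{x_k})$ are positive. Take a triangulation so fine that the closed star of each barycenter in the barycentric subdivision lies in such a chart. The corresponding open stars cover $M$. Those coming from simplices of one dimension are disjoint, so the stars fall into $2n+2$ families of disjoint sets. Fix a subordinate partition of unity.

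Mollify $\alpha$ and $\eta'$ at scale $N^{-n-5}$. The resulting forms $\tilde\alpha$ and $\tilde\eta$ are moderate, with exponents depending only on $n$. For $N$ large they are within $N^{-n-3}$ of $\alpha$ and $\eta'$ in $C^1$. Along the segment from $\alpha$ to $\tilde\alpha$ the volume form changes by at most a fixed multiple of $N^{-3}$. So this segment consists of $N^2$-controlled contact forms, and it is the first piece of our path.

Using the partition of unity, write $\tilde\eta-\tilde\alpha$ as a sum of $J=(2n+1)(2n+2)$ forms $\gamma_1,\dots,\gamma_J$. Each $\gamma_i$ is a sum of terms $a\,dx_k$, one for each star in one family. Each function $a$ is moderate, is supported in a fixed compact subset of its star, and is bounded by a fixed multiple of $\|\tilde\eta-\tilde\alpha\|$. If $\epsilon$ is small, then in each chart the coefficients of every form within $\epsilon$ of one of the partial sums $\tilde\alpha+\gamma_1+\dots+\gamma_i$ lie in a fixed compact interval of $(0,\infty)$.

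We add the $\gamma_i$ in turn. To add a term $a\,dx_k$ to the current contact form $\alpha'$, let $x=x_k$, let $z$ be a small fixed positive multiple of another coordinate, and let $y$ be the remaining coordinates. Then $\alpha'/\alpha'(\partial_z)$ and $a/\alpha'(\partial_z)$ satisfy the hypotheses of Proposition~\ref{primitive}. Apply it and multiply the resulting path by $\alpha'(\partial_z)$. The terms of a single $\gamma_i$ lie in disjoint stars, so they can be treated simultaneously.

After $J$ steps the accumulated error is at most a fixed multiple of $N^{-2}$. For $N$ large this justifies each step and gives both inequalities. Since $J$ depends only on $n$, so do the exponents in the bounds on the forms of the path. Hence these forms are $N^C$-controlled for some $C=C(n)$ and all large $N$. A reparametrization makes the path smooth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{flex}]
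Let $\xi=\ker\alpha$ be a contact structure and $\zeta$ a smooth hyperplane field homotopic to it. Let $\mathcal F$ be the space of smooth nowhere zero 1-forms with the $C^0$-topology. Let $\mathcal A\subset\mathcal F$ be the closure of the set of contact forms that are joined to $\alpha$ by a smooth path of contact forms. Any one contact form is $N$-controlled for all large $N$. So if $\eta\in\mathcal A$, Proposition~\ref{stage} with $N\to\infty$ shows that every $\eta'\in\mathcal F$ within $\epsilon$ of $\eta$ is in $\mathcal A$. Thus $\mathcal A$ is open and closed. The homotopy from $\xi$ to $\zeta$ lifts to a path in $\mathcal F$ starting at $\alpha$, so $\mathcal A$ contains a form $\eta$ defining $\zeta$.

Take $\epsilon,K,N_*$ from Proposition~\ref{stage} for this $\eta$. Join $\alpha$ through contact forms to a form $\alpha^0$ with $\|\alpha^0-\eta\|\leq\epsilon$. Choose $N_0\geq\max(2,N_*,1/\epsilon,\|\eta\|_{C^2})$ so that $\alpha^0$ is $N_0$-controlled, and set $N_{k+1}=N_k^C$. Applying Proposition~\ref{stage} repeatedly with $\eta'=\eta$ and $N=N_k$, we obtain paths of $N_{k+1}$-controlled contact forms from $\alpha^k$ to $\alpha^{k+1}$, where $\|\alpha^{k+1}-\eta\|\leq1/N_k$. For $k\geq1$, any form $\alpha'$ on the path from $\alpha^k$ to $\alpha^{k+1}$ satisfies
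\[
\|\alpha'-\eta\|\leq(K+1)N_{k-1}^{-1},\qquad\|\alpha'-\eta\|_{C^1}\leq2N_{k+1}=2N_{k-1}^{C^2}.
\]
By interpolation, $\|\alpha'-\eta\|_{C^\theta}$ is at most a fixed multiple of $N_{k-1}^{\theta(1+C^2)-1}$. This tends to zero for every $\theta<1/(1+C^2)$. Concatenate all the paths, parametrizing the result by $(0,1]$ so that it is stationary near the junctions and equals $\alpha$ at $t=1$. The kernels form the required family $\xi_t$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Comments}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Borman, Eliashberg and Murphy \cite{BEM} proved that every almost contact structure on a closed manifold is homotopic to an overtwisted contact structure. Together with Theorem~\ref{flex}, this settles the higher dimensional version of the $C^0$-approximation problem of \cite{ET}.

\begin{cor}\label{approx}
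A smooth cooriented hyperplane field $\zeta$ on a closed manifold of odd dimension at least five is a $C^0$-limit of contact structures if and only if the vector bundle $\zeta$ admits a complex structure. In that case every contact structure homotopic to $\zeta$ is a deformation of $\zeta$, and there is an overtwisted one.
\end{cor}

\begin{proof}
Nearby hyperplane fields are isomorphic as vector bundles, and a cooriented contact structure admits a complex structure. Conversely, a complex structure on $\zeta$ is an almost contact structure, so \cite{BEM} and Theorem~\ref{flex} apply.
\end{proof}

In particular the exceptional case in dimension three, the foliation of $S^1\times S^2$ by spheres, becomes approximable after multiplying by a closed symplectic manifold $X$ of positive dimension. This does not conflict with \cite{GY}, where for symplectically aspherical $X$ the same foliation is shown not to admit $C^1$-approximations compatible with its leafwise symplectic form.

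In dimension three, contact structures that are $C^0$-close to a given contact structure are isotopic to it \cite{Colin}. Those close to a given $C^2$-foliation without torus leaves are, apart from a few special foliations, isotopic to one another \cite{Vogel}. Both kinds of rigidity disappear in higher dimensions. For the first, take the limit in Theorem~\ref{flex} to be contact.

\begin{cor}
If two contact structures on a closed manifold of dimension at least five are homotopic as hyperplane fields, then each is a deformation of the other. In particular, every cooriented contact structure on such a manifold is a $C^0$-limit of overtwisted ones.
\end{cor}

For the second, Theorems~\ref{flex} and~\ref{existence} give, on a connected manifold, a single foliation with dense leaves that deforms into all the contact structures in a given cooriented homotopy class. Such a foliation is taut. Etnyre \cite{Etnyre} asked whether universally tight contact structures on 3--manifolds with infinite fundamental group are deformations of Reebless or of taut foliations; see \cite{Bowden} for results in that dimension. Above dimension three, with our notion of deformation, the answer is yes for all cooriented contact structures, with no assumption on tightness or on the fundamental group.

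Next we check that Theorem~\ref{flex} fails for $\theta>n/(n+1)$. The argument is the one used for Jacobian determinants by Brezis and Nguyen \cite{BN}. We may assume $\theta<1$. Let $\gamma_0,\dots,\gamma_n$ be smooth 1-forms supported in a fixed ball of $\R^{2n+1}$. Extend each to a form $\tilde\gamma_i$ on $\R^{2n+1}\times[0,1]$ by mollifying at scale $s$ on the slice $\R^{2n+1}\times\{s\}$ and cutting off near $s=1$. Then $|d\tilde\gamma_i|\leq K\|\gamma_i\|_{C^\theta}s^{\theta-1}$, and Stokes' theorem gives
\[
\Bigl|\int\gamma_0\wedge d\gamma_1\wedge\dots\wedge d\gamma_n\Bigr|
\leq K'\prod_{i=0}^n\|\gamma_i\|_{C^\theta}\int_0^1s^{(n+1)(\theta-1)}\,ds.
\]
The last integral is finite when $\theta>n/(n+1)$. So if contact forms $\alpha_k$ converge to a smooth form $\eta$ in $C^\theta$, then $\alpha_k\wedge(d\alpha_k)^n$ converges to $\eta\wedge(d\eta)^n$ as a distribution, and the limit cannot take both signs in a coordinate ball. But every homotopy class contains a field for which it does, since a $C^0$-small change of $\eta$ can prescribe $d\eta$ at two points.

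The exponent given by our proof is very small, and we have not tried to optimize it. The obstruction just described says nothing about foliations, for which $\eta\wedge(d\eta)^n=0$. We leave two questions open.

\begin{quest}
For which exponents $\theta$ does Theorem~\ref{flex} hold? Does it hold for all $\theta<n/(n+1)$?
\end{quest}

\begin{quest}
Is every contact structure on a closed manifold of dimension at least five a $C^\infty$-deformation of some foliation?
\end{quest}

\begin{thebibliography}{99}

\bibitem{BM}
M.~Bertelson and G.~Meigniez, \emph{Conformal symplectic structures, foliations and contact structures}, arXiv:2107.08839.

\bibitem{BEM}
M.~S. Borman, Y.~Eliashberg and E.~Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. \textbf{215} (2015), 281--361.

\bibitem{Bowden}
J.~Bowden, \emph{Contact structures, deformations and taut foliations}, Geom. Topol. \textbf{20} (2016), 697--746.

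\bibitem{BN}
H.~Brezis and H.-M. Nguyen, \emph{The Jacobian determinant revisited}, Invent. Math. \textbf{185} (2011), 17--54.

\bibitem{CG}
R.~Cardona and F.~Gironella, \emph{Fillability obstructions for high-dimensional confoliations}, arXiv:2410.06918.

\bibitem{Colin}
V.~Colin, \emph{Stabilit\'e topologique des structures de contact en dimension 3}, Duke Math. J. \textbf{99} (1999), 329--351.

\bibitem{CDS}
S.~Conti, C.~De Lellis and L.~Sz\'ekelyhidi, Jr., \emph{$h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings}, in: Nonlinear partial differential equations, Abel Symp. 7, Springer, 2012, 83--116.

\bibitem{ET}
Y.~Eliashberg and W.~Thurston, \emph{Confoliations}, University Lecture Series 13, Amer. Math. Soc., 1998.

\bibitem{Etnyre}
J.~B. Etnyre, \emph{Contact structures on 3--manifolds are deformations of foliations}, Math. Res. Lett. \textbf{14} (2007), 775--779.

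\bibitem{GT}
F.~Gironella and L.~Toussaint, \emph{Existence of conformal symplectic foliations on closed manifolds}, preprint, 2021.

\bibitem{GY}
F.~Gironella and S.~Yu, \emph{On some rigidity results for high-dimensional confoliations}, arXiv:2610.13927.

\bibitem{Gompf}
R.~E. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. (2) \textbf{142} (1995), 527--595.

\bibitem{Meigniez}
G.~Meigniez, \emph{Regularization and minimization of codimension-one Haefliger structures}, J. Differential Geom. \textbf{107} (2017), 157--202; arXiv:0904.2912.

\bibitem{Mori02}
A.~Mori, \emph{A note on Thurston--Winkelnkemper's construction of contact forms on 3-manifolds}, Osaka J. Math. \textbf{39} (2002), 1--11.

\bibitem{Mori09}
A.~Mori, \emph{Reeb foliations on $S^5$ and contact 5-manifolds violating the Thurston--Bennequin inequality}, arXiv:0906.3237.

\bibitem{Nash}
J.~Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. (2) \textbf{60} (1954), 383--396.

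\bibitem{Thurston}
W.~P. Thurston, \emph{Existence of codimension-one foliations}, Ann. of Math. (2) \textbf{104} (1976), 249--268.

\bibitem{Vogel}
T.~Vogel, \emph{On the uniqueness of the contact structure approximating a foliation}, Geom. Topol. \textbf{20} (2016), 2439--2573.

\end{thebibliography}

\end{document}
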